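\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Existence of steady K\"ahler-Ricci solitons]{Existence of steady K\"ahler-Ricci solitons without a model at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a topological criterion for a Calabi-Yau manifold with a contracting $\C^*$-action to carry complete steady K\"ahler-Ricci solitons in every K\"ahler class. The criterion requires no Einstein metric, and it also bounds the dimension of the set of solitons from below. As an application, every such manifold carries solitons in all K\"ahler classes after taking the product with some $\C^k$.
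\end{abstract}

\maketitle

\section{Introduction}

A K\"ahler form $\omega$ is a \textit{steady gradient K\"ahler-Ricci soliton} if
\begin{align}\label{soliton}
\Ric(\omega)=\mathcal{L}_X\omega
\end{align}
for a real holomorphic gradient vector field $X$. Equation (\ref{soliton}) forces the canonical bundle to be flat. In analogy with the Calabi conjecture, one would like to know which non-compact manifolds with flat canonical bundle carry complete solutions, in which K\"ahler classes, and how many. The last two questions are raised in the introduction of \cite{Sch1}, where $X$ has the opposite sign.

Most known examples come from a symmetric or explicit ansatz (\cite{Ham}, \cite{Cao}, \cite{DW}, \cite{AC}, \cite{Cif}, \cite{CCL}, \cite{Zha}). In this way, Sch\"afer \cite{Sch1} treated the canonical bundle of a compact K\"ahler manifold whose Ricci form has constant non-negative eigenvalues, as well as certain bundles of higher rank. The other examples are obtained by correcting a soliton which is already known near infinity (\cite{BM}, \cite{CD}, \cite{Sch2}). The result closest to ours is due to Conlon-Deruelle \cite{CD}, who found a soliton in each K\"ahler class of an equivariant crepant resolution of a Ricci-flat K\"ahler cone. For the canonical bundle of a Fano manifold with its fibrewise action, their hypothesis means that the base is K\"ahler-Einstein.

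In this article, we replace such metric hypotheses by a topological one. We call a connected non-compact K\"ahler manifold $N$ with a holomorphic $\C^*$-action \textit{conical} if
\begin{itemize}
\item[(i)] $\lim_{\lambda\to0}\lambda\cdot x$ exists for each $x\in N$, and
\item[(ii)] there is a proper holomorphic map $F:N\to\C^q$ such that $F(\lambda\cdot x)=\lambda^mF(x)$ for some integer $m\geq1$.
\end{itemize}
We call it \textit{Calabi-Yau} if $K_N$ admits a flat Hermitian metric. No Ricci-flat metric is assumed to exist, the cone $F(N)$ may have non-isolated singularities, and all fibres of $F$ may have positive dimension.

The flat metric can be chosen so that its volume form satisfies $\lambda^*\mu=|\lambda|^{2a}\mu$ for an integer $a\geq1$. We let $X$ be the generator of the flow $x\mapsto e^{s/2a}\cdot x$. On $N^\circ=\{F\neq0\}$, consider the plurisubharmonic (psh) functions $\chi$ with
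\begin{align}\label{homogeneous}
\chi(\lambda\cdot x)=\chi(x)+a\log|\lambda|^2 .
\end{align}
Modulo constants, they form a compact convex set $\cP$ in the $L^1_{\rm loc}$-topology. We are interested in its closed subset
\[
\cN=\{\chi\in\cP \;|\; e^{-\chi}\text{ is not locally integrable on }N^\circ\}.
\]
If $N$ is the canonical bundle of a Fano manifold $B$, then $\cN$ is the space of closed positive currents in $c_1(B)$ with non-trivial multiplier ideal.

Recall that a compact metric space is \textit{cell-like} if it is non-empty and each continuous map from it to a finite polyhedron is null-homotopic. A cell-like space has the \v{C}ech cohomology of a point. Our main result is the following.

\begin{theorem}\label{main}
Let $N$ be a conical Calabi-Yau manifold for which $\cN$ is not cell-like. Then every K\"ahler class of $N$ contains a complete $S^1$-invariant steady gradient K\"ahler-Ricci soliton with vector field $X$.

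If some continuous map $\cN\to S^k$ is not null-homotopic, then every K\"ahler class contains a family of such solitons which is compact in $C^\infty_{\rm loc}$ and has covering dimension at least $k+1$.
\end{theorem}

Since all K\"ahler classes occur, rescaling shows that $X$ may be replaced by any positive multiple. The case $\cN=\emptyset$ is reminiscent of the criteria of Tian \cite{Tia} and Nadel \cite{Nad} for K\"ahler-Einstein metrics. The idea of using the topology of a space of degenerations is modelled on the barycentre spaces of Djadli-Malchiodi \cite{DM} and on B\"ohm's complex for homogeneous Einstein metrics \cite{Boh}.

The hypothesis can be verified under a condition of Tian-Yau type \cite{TY}. Let $W$ be the finite-dimensional space of holomorphic functions on $N$ with $w(\lambda\cdot x)=\lambda^aw(x)$.

\begin{theorem}\label{divisor}
Let $N$ be a conical Calabi-Yau manifold with $\dim W=d+1\geq2$. Suppose that the divisor of some $w_0\in W$ in $N^\circ$ is non-empty, reduced, smooth and connected. Then there is a map $\cN\to S^{2d}$ which is not null-homotopic. In particular, Theorem \ref{main} applies with $k=2d$.
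\end{theorem}

This covers, for example, every bundle $E\to B$ of rank $\geq3$ over a compact K\"ahler manifold such that $\det E\cong K_B$ and $E^*$ is globally generated. It also implies that, up to a Euclidean factor, the canonical bundle is the \textit{only} obstruction to existence.

\begin{theorem}\label{stable}
For a conical K\"ahler manifold $M$, the following are equivalent.
\begin{itemize}
\item[(i)] $K_M$ admits a flat Hermitian metric.
\item[(ii)] For some $k$, there is a steady gradient K\"ahler-Ricci soliton on $M\times\C^k$.
\item[(iii)] For all large $k$, every K\"ahler class of $M\times\C^k$ contains a complete steady gradient K\"ahler-Ricci soliton whose vector field generates the diagonal action of $\R_+\subset\C^*$.
\end{itemize}
\end{theorem}

In particular, the total space of $K_B\oplus\mathcal{O}_B^{\oplus k}$ carries solitons in all K\"ahler classes for \textit{every} Fano manifold $B$, K-unstable ones included, with $k$ depending only on $\dim B$.

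Our method has a price. In contrast to \cite{Sch1} and \cite{CD}, we do not determine the asymptotic geometry of the solitons, and we do not prove that their potentials are proper. The criterion is not a necessary condition (Example \ref{kleinian}), and we do not decide whether $k=0$ suffices for all Fano manifolds.

The strategy is to attach to each smooth $\psi\in\cP$ a metric on a compactification of $N$ which solves (\ref{soliton}) up to a high level $T$ of its moment map. Its K\"ahler quotient at a fixed level is described by a function $\chi$ close to $\cP$. (The relation between soliton equations and K\"ahler quotients was studied in \cite{LT}.) If $\chi$ stays away from $\cN$ as $T\to\infty$, the metrics converge to a complete soliton. If this is impossible, then $\psi\mapsto\chi$ contracts $\cN$ within any of its neighbourhoods.

Section 2 fixes the notation. The approximate solitons are constructed in Section 3 and their convergence is studied in Section 4. We prove Theorem \ref{main} in Section 5, and Theorems \ref{divisor} and \ref{stable} in Section 6.

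\section{Conical Calabi-Yau manifolds}

From now on, $N$ is a conical Calabi-Yau manifold of complex dimension $n$. A K\"ahler class is a de Rham class containing a K\"ahler form, and \textit{invariant} means $S^1$-invariant.

\subsection{Notation and set-up}
All fixed points lie in the compact set $F^{-1}(0)$. An invariant pluriharmonic function on $N$ is constant along each map $\C\ni\lambda\mapsto\lambda\cdot x$. It therefore takes all its values on $F^{-1}(0)$, and is constant by the maximum principle.

A flat metric on $K_N$ is the same as a volume form $\mu$ with vanishing Ricci form. After averaging $\log\mu$, we may assume that $\mu$ is invariant. The divergence of the generator of $\R_+\subset\C^*$ is then invariant and pluriharmonic, so $\lambda^*\mu=|\lambda|^{2a}\mu$ for a constant $a$. It is an integer, being the sum of the weights at a fixed point. It is positive because $|\lambda|<1$ maps $\{|F|\leq1\}$ into its interior. We set
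\[
x_s=e^{s/2a}\cdot x,\qquad t=\frac am\log|F|^2,\qquad A=\{0\leq t\leq1\},
\]
so that $Xt=1$ and $\mathcal{L}_X\mu=\mu$. The mean value of $u$ over $(A,\mu)$ is denoted by $\av u$. If $\xi(x_s)=\xi(x)+s$ on $N^\circ$, then Fubini's theorem gives
\begin{align}\label{fubini}
\int_{N^\circ}g(\xi)\,\mu=\int_Ae^{-\xi}\mu\cdot\int_\R g(y)e^y\,dy\qquad\text{for all }g\geq0 .
\end{align}

Let $Z=X-iJX$. A \textit{moment map} for an invariant K\"ahler form $\omega$ is a real function $f$ with $\iota_Z\omega=i\bar\partial f$. In this case $X$ is a constant multiple of $\nabla f$, and
\begin{align}\label{moment}
\mathcal{L}_X\omega=\ddb f,\qquad Xf=|Z|^2=|\partial f|^2 .
\end{align}

\begin{lemma}
Every K\"ahler class contains an invariant K\"ahler form $\omega_0$ with a proper moment map $f_0\geq0$.
\end{lemma}

\begin{proof}
Averaging gives an invariant K\"ahler form. On the universal cover it has a moment map, which is a Morse-Bott function with even indices. All trajectories of $X$ converge as $s\to-\infty$, so the cover is the disjoint union of countably many unstable manifolds. Those belonging to local minima are open. The others have real codimension at least two and cannot disconnect the cover. Hence the local minima form a single connected set. Deck transformations preserve this set and change the moment map by constants, so the moment map descends to $N$. It increases along $X$ and is therefore bounded below. Adding $\ddb|F|^2$ to the K\"ahler form makes it proper.
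\end{proof}

We fix the K\"ahler class, $\omega_0$ and $f_0$, as well as a number $\sigma_0>\max_{F^{-1}(0)}f_0$. If $\varphi$ is invariant and $\omega=\omega_0+\ddb\varphi$ is positive, then $\omega$ has the moment map $f=f_0+X\varphi$. By (\ref{moment}), it solves (\ref{soliton}) provided that
\begin{align}\label{MA}
e^f\omega^n=\mu .
\end{align}
We write $\Delta=\tr_\omega\ddb$ and $L=\Delta+X$. Up to a constant factor, $L$ is the weighted Laplace operator of the measure $e^f\omega^n$.

\subsection{Homogeneous plurisubharmonic functions}
We use two facts about psh functions. For the first one, and for the theorems of Kiselman, Lelong, Siu and Skoda quoted later, see \cite{Dem2} and \cite{GuZe}. The second one combines the openness theorem (\cite{Ber}, \cite{GZ}) with the semicontinuity theorem of \cite{DK}.

\begin{itemize}
\item[(P1)] Let $\theta$ be a smooth closed $(1,1)$-form on a connected complex manifold. Consider a family of $\theta$-psh functions which is locally uniformly bounded above and whose suprema over a fixed compact set are bounded below. Then the family is relatively compact in $L^1_{\rm loc}$. On each compact set, $\int e^{-\gamma u}$ is uniformly bounded for some $\gamma>0$.
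\item[(P2)] Suppose that $u$ is psh and $e^{-u}$ is integrable near a compact set $K$. Then there is $\eta>0$ such that $e^{-(1+\eta)u}$ is integrable near $K$. If $u_j\to u$ in $L^1_{\rm loc}$ with $u_j$ psh, then $e^{-\gamma u_j}\to e^{-\gamma u}$ in $L^1$ near $K$ for $0<\gamma<1+\eta$.
\end{itemize}

We normalise the elements of $\cP$ by $\av\chi=0$ and view $\cP$ as a subset of the Banach space $\cE=\{u\in L^1(A,\mu)\,|\,\av u=0\}$. Condition (\ref{homogeneous}) says that $\chi$ is invariant and $X\chi=1$. By (P1), $\cP$ is compact. By (P2), the set $\cN=\{\chi\in\cP\,|\,\int_Ae^{-\chi}\mu=\infty\}$ is closed.

Let $\pi:N\to N_0$ be the Stein factorisation of $F$. The normal space $N_0$ is equivariantly finite over $\C^q$. It is thus the affine variety of the graded ring $S$ spanned by the homogeneous holomorphic functions on $N$. Psh functions are constant on the fibres of $\pi$, as these are compact and connected.

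\begin{lemma}\label{dense}
The set $\cP^\infty$ of smooth elements is dense in $\cP$.
\end{lemma}

\begin{proof}
Choose $l$ such that a basis $F'$ of $S_l$ embeds the normal variety $\operatorname{Proj}S$ into a projective space, and put $t'=\frac al\log|F'|^2$. For $\chi\in\cP$, the function $\chi-t'$ is $\C^*$-invariant and constant on the fibres of $\pi$. So it descends to an $\frac al\omega_{FS}$-psh function on $\operatorname{Proj}S$. By \cite{CGZ}, such a function is the decreasing limit of restrictions of smooth $\frac al\omega_{FS}$-psh functions on projective space. We pull these back and add $t'$.
\end{proof}

\subsection{K\"ahler cuts}
The quotient $\bar N$ of $(N\times\C)\setminus(F^{-1}(0)\times\{0\})$ by the diagonal $\C^*$-action is a compact orbifold. It is the union of $N$ and the divisor $Y=N^\circ/\C^*$. Smoothness on $\bar N$ is understood in orbifold charts. If $z$ is a local equation of $Y$, then $e^{-t/a}$ is $|z|^2$ times a smooth positive function, $X$ vanishes along $Y$, and
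\begin{align}\label{volumeatY}
e^{-(1+1/a)t}\mu\quad\text{is a smooth volume form near }Y.
\end{align}

Put $G(x,s)=\int_0^sf_0(x_r)\,dr$. For $\sigma\geq\sigma_0$, the K\"ahler quotient of $N\times\C$ at level $\sigma$ is a K\"ahler form $\omega_\sigma$ on $\bar N$, called the K\"ahler cut \cite{BGL}. On $N$ it is given by
\[
\omega_\sigma=\omega_0+\ddb u_\sigma,\qquad u_\sigma(x)=\min_{s\in\R}\big(G(x,s)+e^{s/a}-\sigma s\big),
\]
and $(N,\omega_\sigma)$ is equivariantly symplectomorphic to $(\{f_0<\sigma\},\omega_0)$. Since $G(x_s,r)=G(x,s+r)-G(x,s)$, we have for fixed $\sigma$
\begin{align}\label{usigma}
u_\sigma(x_s)=\sigma s-G(x,s)+O(1)\qquad(x\in A,\ s\geq0).
\end{align}

For $T\geq\sigma_0$, we call an invariant function $\varphi$ on $N$ \textit{$T$-admissible} if $\varphi-u_T$ is smooth on $\bar N$ and $\omega=\omega_0+\ddb\varphi$ is K\"ahler on $\bar N$. Then $f$ is smooth on $\bar N$ with $0\leq f\leq T$. It equals $T$ exactly on $Y$, and $f<\sigma_0$ on $F^{-1}(0)$. Integration by parts shows that the measure $f_*(\omega^n)$ does not depend on $\varphi$. Hence
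\begin{align}\label{DH}
\int_{\{f\leq\sigma\}}e^f\omega^n=V(\sigma):=\int_{\{f_0\leq\sigma\}}e^{f_0}\omega_0^n\qquad\text{for }\sigma\leq T .
\end{align}

\section{Approximate solitons}

In this section, we solve a truncated version of (\ref{MA}) on $\bar N$. The main point is that the truncation only affects the highest levels of $f$, uniformly in the data.

\subsection{The Monge-Amp\`ere equation}
Fix a smooth convex function $H$ on $\R$ with $H(y)=0$ for $y\leq-1$ and $H(y)=(1+1/a)y$ for $y\geq1$. Given $\psi\in\cP^\infty$ and $T>\sigma_0$, define $c\in\R$ and $h$ by
\begin{align}\label{defc}
e^c=\frac{1}{V(T)}\int_\R e^{y-H(y)}dy\cdot\int_Ae^{-\psi}\mu,\qquad h=H(\psi+c).
\end{align}
Then $h\geq0$ is smooth and psh on $N$. By (\ref{fubini}) and (\ref{volumeatY}), $e^{-h}\mu$ is a smooth volume form on $\bar N$ of total mass $V(T)$.

\begin{prop}\label{approx}
Up to a constant, there is a unique $T$-admissible $\varphi$ with
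\begin{align}\label{truncated}
e^f\omega^n=e^{-h}\mu .
\end{align}
Modulo constants, $\varphi-u_T\in C^\infty(\bar N)$ depends continuously on $\psi$ as $\psi$ ranges over the convex hull of finitely many elements of $\cP^\infty$.
\end{prop}

We call $\omega$ the \textit{approximate soliton} with data $(\psi,T)$. Equations of this type were studied by Zhu \cite{Zhu}. We recall the argument, because its two ingredients are needed again in Section 4.

\begin{lemma}\label{chernlu}
Let $\hat\omega$ be an invariant K\"ahler form on $\bar N$. On an open subset, let $\omega=\hat\omega+\ddb v$ be an invariant K\"ahler form with moment map $f$, and put $\Lambda=\tr_\omega\hat\omega$.
\begin{itemize}
\item[(i)] If $\Ric(\omega)-\mathcal{L}_X\omega\geq-C\hat\omega$, then for some $b=b(\hat\omega,C)>0$,
\[
L(\log\Lambda-bv)\geq\Lambda-b(n+1+Xv).
\]
\item[(ii)] Suppose that $v$ is bounded, that $\omega$ is uniformly equivalent to $\hat\omega$, and that $\log(e^f\omega^n/\hat\omega^n)$ is bounded in $C^\infty$. Then $v$ satisfies interior $C^\infty$-estimates depending only on these bounds.
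\end{itemize}
\end{lemma}

\begin{proof}
The Chern-Lu inequality reads $\Delta\log\Lambda\geq\Lambda^{-1}\langle\Ric(\omega),\hat\omega\rangle_\omega-C'\Lambda$. Moreover $X\Lambda=\tr_\omega\mathcal{L}_X\hat\omega-\langle\mathcal{L}_X\omega,\hat\omega\rangle_\omega$. Hence $L\log\Lambda\geq-C''(\Lambda+1)$, and (i) follows from $Lv=n-\Lambda+Xv$.

In (ii), $df$ is bounded because $i\bar\partial f=\iota_Z\omega$. So the local potentials of $\omega$ have bounded complex Hessian and positive Lipschitz Monge-Amp\`ere density. This implies interior $C^{2,\alpha}$-estimates by \cite{Wan}, and Schauder theory gives the rest.
\end{proof}

\begin{proof}[Proof of Proposition \ref{approx}]
We solve $e^f\omega^n=\nu$ along the segment of volume forms $\nu$ from the one given by $\omega_T$ to $e^{-h}\mu$. By (\ref{DH}), both sides always have mass $V(T)$. The linearisation $L$ is self-adjoint and its kernel consists of the constants. This gives openness and continuous dependence.

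Since $0\leq f\leq T$, the ratio $\omega^n/\omega_T^n$ is bounded above and below. Yau's Moser iteration \cite{Yau}, which is unchanged on a compact orbifold, bounds the oscillation of $\varphi-u_T$. Lemma \ref{chernlu} with $\hat\omega=\omega_T$ and the maximum principle then give closedness. Uniqueness follows from the strong maximum principle.
\end{proof}

\subsection{The length of the vector field}

\begin{lemma}\label{speed}
There are constants $C_1,C_2$, independent of $\psi$ and $T$, such that each approximate soliton satisfies $Xf\leq C_1$, and $\psi+c<-1$ on $\{f<T-C_2\}$. In particular, $h=0$ on this set.
\end{lemma}

\begin{proof}
Put $Q=Xf$ and $y=\psi+c$. Differentiating (\ref{truncated}) twice along $X$ gives
\[
\Delta f+Q=1-H'(y),\qquad LQ=|\ddb f|^2-H''(y).
\]
As $Q$ vanishes on $Y$, it attains its maximum in $N$. There we have $(\Delta f)^2\leq n|\ddb f|^2\leq nH''$, and so $Q\leq C_1:=1+(n\sup H'')^{1/2}$.

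Since $Z$ is holomorphic, $|\partial Q|^2\leq Q\,|\ddb f|^2$. On $\{y>1\}$ we have $Q>0$ and $H''=0$, hence $L\log Q\geq0$. Also $Ly\geq1$. The function $\log Q+y/2a$ tends to $-\infty$ at $Y$ because $Q=O(e^{-y/a})$. By the maximum principle, $Q\leq C_1e^{-(y-1)/2a}$ on $\{y\geq1\}$. If $y(x)\geq-1$, we conclude that
\[
T-f(x)=\int_0^\infty Q(x_s)\,ds\leq(2+2a)C_1=:C_2. \qedhere
\]
\end{proof}

\subsection{The Legendre transform}
Consider an approximate soliton and let $\sigma_0\leq\sigma<T$. Along each trajectory in $N^\circ$, the function $f$ increases strictly from a value below $\sigma_0$ to $T$. So we can define smooth functions $\xi_\sigma$ and $\varphi^\sigma$ on $N^\circ$ by
\[
f(x_{-\xi_\sigma(x)})=\sigma,\qquad\varphi^\sigma(x)=\min_{s\in\R}\big(\varphi(x_s)+G(x,s)-\sigma s\big).
\]
The bracket has $s$-derivative $f(x_s)-\sigma$, so the minimum is attained at $s=-\xi_\sigma(x)$. Hence $\varphi^\sigma\leq\varphi$ with equality on $\{f=\sigma\}$, and
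\begin{align}\label{legendre}
\partial_\sigma\varphi^\sigma=\xi_\sigma,\qquad\varphi^\sigma(x_s)=\varphi^\sigma(x)+\sigma s-G(x,s).
\end{align}
The pullback of $\omega$ under $(x,\lambda)\mapsto\lambda\cdot x$ is $\omega_0+\ddb(\varphi(x_s)+G(x,s))$ with $s=a\log|\lambda|^2$. Thus $\varphi^\sigma$ is $\omega_0$-psh by Kiselman's minimum principle. The functions $\varphi^\sigma/\sigma$ are $\sigma_0^{-1}\omega_0$-psh and their $X$-derivatives are locally uniformly bounded. So (P1) gives a constant $C_3$, independent of $\psi$, $T$ and $\sigma$, with
\begin{align}\label{supmean}
\sup_A\varphi^\sigma\leq\av{\varphi^\sigma}+C_3\sigma .
\end{align}
Note that $\{\xi_\sigma\leq0\}=\{f\leq\sigma\}\cap N^\circ$. From (\ref{fubini}), (\ref{DH}) and Lemma \ref{speed} we therefore obtain
\begin{align}\label{mass}
\int_Ae^{-\xi_\sigma}\mu=V(\sigma)\quad\text{and}\quad\xi_\sigma\geq\psi+c\qquad\text{for }\sigma<T-C_2 .
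\end{align}

For $\sigma_0+1\leq\tau<T-C_2$, we define the \textit{profile at level $\tau$} by
\[
\chi=\frac{\varphi^\tau-\av{\varphi^\tau}}{\tau-\sigma_0}.
\]
It lies in the set $\cP_\tau$ of invariant quasi-psh functions $u$ on $N^\circ$ with
\[
\av u=0,\qquad\ddb u\geq-\frac{\omega_0}{\tau-\sigma_0},\qquad|Xu-1|\leq\frac{\sigma_0+f_0}{\tau-\sigma_0}.
\]
These sets are convex, and compact in $L^1_{\rm loc}(N^\circ)$ by (P1). They decrease to $\cP$ as $\tau\to\infty$. We regard their elements as points of $\cE$ by restriction to $A$. Since $\xi_\sigma$ decreases in $\sigma$, (\ref{legendre}) implies
\begin{align}\label{chord}
\xi_\tau\leq\zeta:=\frac{\varphi^\tau-\varphi^{\sigma_0}}{\tau-\sigma_0}\leq\xi_{\sigma_0}.
\end{align}

The next lemma says that the profile inherits the singularities of the data.

\begin{lemma}\label{persist}
Let $\sigma_0+1\leq\tau<T-C_2$. There is $\varepsilon_T>0$ such that for each $\psi\in\cP^\infty$, the profile $\chi$ with data $(\psi,T)$ satisfies
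\[
\int_Ae^{-\max(\chi,\psi)}\mu\geq\varepsilon_T\int_Ae^{-\psi}\mu .
\]
\end{lemma}

\begin{proof}
By (\ref{mass}) and (\ref{chord}), $\psi+c\leq\zeta\leq\xi_{\sigma_0}$. In particular $\av\zeta\geq c$. On $A$, (\ref{supmean}) gives
\[
\chi=\zeta-\av\zeta+\frac{\varphi^{\sigma_0}-\av{\varphi^{\sigma_0}}}{\tau-\sigma_0}\leq\xi_{\sigma_0}-c+C_3\sigma_0 .
\]
The same upper bound holds for $\psi$. By (\ref{mass}), the integral on the left of the claim is thus at least $e^{c-C_3\sigma_0}V(\sigma_0)$. Now insert (\ref{defc}).
\end{proof}

\section{Convergence to a complete soliton}

We now show that an integral bound on a single profile controls the entire metric.

\begin{prop}\label{compactness}
Fix $\tau\geq\sigma_0+1$ and $\eta>0$. Let $\omega_j$ be approximate solitons with data $(\psi_j,T_j)$, where $T_j\to\infty$. Suppose that their profiles $\chi_j$ at level $\tau$ satisfy
\begin{align}\label{klt}
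\sup_j\int_Ae^{-(1+\eta)\chi_j}\mu<\infty .
\end{align}
Then a subsequence converges in $C^\infty_{\rm loc}(N)$ to a complete invariant K\"ahler form $\omega_\infty=\omega_0+\ddb\varphi_\infty$ solving (\ref{MA}). Along this subsequence, $\chi_j$ converges in $\cE$ to a limit which depends only on $\omega_\infty$.
\end{prop}

\begin{proof}
We drop the index $j$, assume $T>\tau+C_2$ and normalise $\av{\varphi^\tau}=0$. All constants are independent of $j$. The sets $\{t\leq R\}$ are understood to contain $F^{-1}(0)$.

\medskip\noindent\textit{Step 1: The upper bound.}
By (\ref{mass}), (\ref{chord}), (\ref{supmean}) and (\ref{klt}),
\[
V(\sigma_0)\leq\int_Ae^{-\zeta}\mu=\int_Ae^{-\chi}e^{\varphi^{\sigma_0}/(\tau-\sigma_0)}\mu\leq Ce^{\av{\varphi^{\sigma_0}}/(\tau-\sigma_0)}=Ce^{-\av\zeta}.
\]
Hence $\av{\xi_\tau}\leq\av\zeta\leq C$. Together with (\ref{mass}), this bounds $\xi_\tau$ in $L^1(A)$.

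Since $Xf\leq C_1$, we have $\xi_\sigma\leq\xi_\tau-(\sigma-\tau)/C_1$ for $\tau\leq\sigma<T$. Integrating in $\sigma$ yields
\[
\av{\varphi^\sigma}\leq C(\sigma-\tau)-\frac{(\sigma-\tau)^2}{2C_1}.
\]
By (\ref{legendre}) and (\ref{supmean}), it follows that $\varphi^\sigma\leq C_R$ on $\{0\leq t\leq R\}$ for all these $\sigma$. At a point of this set with $f(x)\geq\tau$, we get $\varphi(x)=\varphi^{f(x)}(x)\leq C_R$. If $f(x)<\tau$, then
\[
\varphi(x)=\varphi^\tau(x)+\int_0^{-\xi_\tau(x)}(\tau-f(x_s))\,ds\leq C_R+\tau|\xi_\tau(x)| .
\]
So the positive part of $\varphi$ is bounded in $L^1(\{0\leq t\leq R\})$ for each $R$. As $\varphi$ is $\omega_0$-psh, the mean value inequality and the maximum principle give
\begin{align}\label{upper}
\varphi\leq C_R\quad\text{on }\{t\leq R\}.
\end{align}

\medskip\noindent\textit{Step 2: The lower bound.}
Put $\gamma_0=(1+\eta)/(\tau-\sigma_0)$. Choose $\sigma_1\in(\sigma_0,\tau)$ close to $\sigma_0$ and $p>1$ close to $1$ such that
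\begin{align}\label{exponents}
\gamma_0(\tau-\sigma_1)>p+\frac{p-1}{a}.
\end{align}
Let $v_1=\varphi-u_{\sigma_1}$ and $g=\mu/\omega_{\sigma_1}^n$. From $\varphi\geq\varphi^\tau$, (\ref{usigma}) and (\ref{legendre}) we obtain
\[
v_1(x_s)\geq(\tau-\sigma_0)\chi(x)+(\tau-\sigma_1)s-C\qquad(x\in A,\ s\geq0).
\]
By (\ref{volumeatY}), the pullback of $g^p\omega_{\sigma_1}^n$ under $x\mapsto x_s$ is at most $Ce^{(p+(p-1)/a)s}\mu$ on $A$. So (\ref{klt}) and (\ref{exponents}) bound the integral of $e^{-\gamma_0v_1}g^p\omega_{\sigma_1}^n$ over $\{t\geq0\}$. On $\{t\leq0\}$ we apply (P1), using (\ref{upper}) and $\sup_A\varphi\geq0$. Altogether there is $\gamma\in(0,\gamma_0]$ with
\begin{align}\label{Lp}
\int_{\{v_1\leq0\}}e^{-\gamma v_1}g^p\,\omega_{\sigma_1}^n\leq C .
\end{align}

We now use B\l ocki's local argument \cite{Blo}, which also enters \cite{CD}. It rests on the following consequence of Ko\l odziej's estimate \cite{Kolo} and the comparison principle. If $O$ is an open subset of a fixed ball in $\C^n$, and $U\in C^\infty(O)\cap C^0(\bar O)$ is psh and vanishes on $\partial O$, then
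\[
-\inf_O U\leq C\|\det(U_{k\bar l})\|_{L^p(O)}^{1/n}.
\]

Since $T>\sigma_1$, the function $v_1$ tends to $+\infty$ at $Y$ and has a minimum point $x^*\in N$. In one of finitely many orbifold charts of $\bar N$, take a ball of uniform small radius around $x^*$. By Taylor expansion, $\omega_{\sigma_1}$ has a potential $\rho\geq0$ on this ball with $\rho(x^*)=0$ and $\rho\geq2\beta$ on the boundary, where $\beta>0$ is uniform. Put $U=\rho+v_1-v_1(x^*)-\beta$ and $O=\{U<0\}$. The closure of $O$ meets neither $Y$ nor the boundary of the ball. On $O$ we have $(\ddb U)^n=\omega^n\leq\mu$ and $v_1<v_1(x^*)+\beta$. If $v_1(x^*)\leq-\beta$, then (\ref{Lp}) gives
\[
\beta^{np}\leq C\int_Og^p\,\omega_{\sigma_1}^n\leq Ce^{\gamma v_1(x^*)}.
\]
Hence $v_1\geq-C$. By (\ref{usigma}), the function $v=\varphi-u_{\sigma_0}$ then satisfies
\begin{align}\label{lower}
v\geq(\sigma_1-\sigma_0)t_+-C,\qquad\text{where }t_+=\max(t,0).
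\end{align}

\medskip\noindent\textit{Step 3: Higher order estimates.}
We have $Xv\geq f-\sigma_0$ and $Xf\leq C_1$. Integrating backwards along a trajectory for the time $(f-\sigma_0)_+/C_1$ and using (\ref{lower}), we find
\begin{align}\label{fbound}
(f-\sigma_0)_+^2\leq2C_1(v+C).
\end{align}
Since $\Ric(\omega)-\mathcal{L}_X\omega=\ddb h\geq0$, Lemma \ref{chernlu}(i) applies on $N$ with $\hat\omega=\omega_{\sigma_0}$ and a uniform $b$. For each $j$, the trace $\Lambda$ is bounded on $\bar N$, so by (\ref{lower}) the function $\log\Lambda-bv$ attains its maximum in $N$. At that point $\Lambda\leq b(n+1+f)$, and (\ref{fbound}) bounds the maximum. Thus $\Lambda\leq Ce^{bv}$.

On $\{t\leq R\}$, the functions $v$, $f$ and $\Lambda$ are therefore bounded. As $\omega^n\leq\mu$, the form $\omega$ is uniformly equivalent to $\omega_{\sigma_0}$ there. By Lemma \ref{speed}, $h$ vanishes on this set for large $j$. Lemma \ref{chernlu}(ii) now yields a subsequence along which $\varphi$ converges in $C^\infty_{\rm loc}$ to a solution $\varphi_\infty$ of (\ref{MA}).

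Since $\xi_\tau$ is bounded in $L^1(A)$, Fatou's lemma shows that the moment map of $\omega_\infty$ takes the value $\tau$ on almost every trajectory. On these trajectories, $\varphi^\tau$ converges to the Legendre transform of $\varphi_\infty$. By compactness of $\cP_\tau$, the profiles converge in $\cE$. The limit depends only on $\omega_\infty$, because $\omega_\infty$ determines its invariant potential up to a constant.

\medskip\noindent\textit{Step 4: Completeness.}
Fix $o\in N$ and $R>0$, and let $B_R$ be the ball around $o$ with respect to $\omega=\omega_j$. By (\ref{moment}) and Lemma \ref{speed}, $|df|\leq C$ everywhere, so $0\leq f\leq C_R$ on $B_{10R}$. For large $j$, this ball is therefore relatively compact in $\{f<T-C_2\}\subset N$. There, the Bakry-\'Emery Ricci tensor of $(\omega,\mu)$ vanishes.

Consequently, volume doubling and the Neumann-Poincar\'e inequality hold for $\mu$ on the balls inside $B_{3R}$, with constants independent of $j$ (\cite[Section 3]{MW}). Moser iteration \cite{SC} then gives the weak Harnack inequality for supersolutions of $L$ and, for each exponent $\kappa>0$, the $L^\kappa$-mean value inequality for subsolutions.

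By (\ref{lower}), there is a constant $C$ such that $u=v+C\geq1+(\sigma_1-\sigma_0)t_+$. On $B_{10R}$ we have $Lu\leq n+f\leq C_Ru$. On the other hand, $Lt_+\geq0$ weakly, because $t_+$ is psh and increases along $X$. For some $\kappa=\kappa(R)>0$, the two inequalities give
\[
\sup_{B_R}t_+\leq C_R\Big(\frac1{\mu(B_{2R})}\int_{B_{2R}}u^\kappa\mu\Big)^{1/\kappa}\leq C_R'\,u(o)\leq C_R''.
\]
A curve from $o$ of $\omega_\infty$-length less than $R$ has $\omega_j$-length less than $R$ for large $j$. So it stays in the compact set $\{t\leq C_R''\}$, and $\omega_\infty$ is complete.
\end{proof}

\section{The topological criterion}

\subsection{Deforming $\cN$ through profiles}
Write $\omega(\psi,T)$ for the approximate soliton with data $(\psi,T)$ and $\chi(\psi,T)$ for its profile.

\begin{prop}\label{homotopy}
Let $\Sigma\subset\cE$ be closed and disjoint from $\cN$. Then there is a level $\tau\geq\sigma_0+1$ with the following properties.
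\begin{itemize}
\item[(i)] Proposition \ref{compactness} applies to each sequence of approximate solitons with $T_j\to\infty$ whose profiles lie in $\Sigma$.
\item[(ii)] For each $T>\tau+C_2$, there is a continuous map $r$ from $\cP$ to the convex hull of a finite subset of $\cP^\infty$ such that $\cN\ni\psi\mapsto\chi(r(\psi),T)$ is homotopic to the inclusion within $\cE\setminus\Sigma$.
\end{itemize}
\end{prop}

\begin{proof}
We claim that there are $\tau$, $\eta>0$ and $C$ with
\begin{align}\label{uniformklt}
\int_Ae^{-(1+\eta)u}\mu\leq C\qquad\text{for all }u\in\cP_\tau\cap\Sigma .
\end{align}
Otherwise there are $u_j\in\cP_j\cap\Sigma$ with $\int_Ae^{-(1+1/j)u_j}\mu\geq j$. A subsequence converges to some $u\in\cP\cap\Sigma$, and $e^{-u}$ is locally integrable. After adding local potentials of $\omega_0/(j-\sigma_0)$ to $u_j$, this contradicts (P2). This proves the claim, and hence (i). It also gives a bound $C'$ for $\int_Ae^{-u}\mu$ on $\cP_\tau\cap\Sigma$.

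By Lemma \ref{dense}, $\cP$ has a finite $\varepsilon$-net in $\cP^\infty$. A partition of unity gives a continuous map $r$ to its convex hull with $\|r(\psi)-\psi\|_{\cE}\leq\varepsilon$. We choose $\varepsilon$ smaller than the distance from $\cN$ to $\Sigma$. Then for $\psi\in\cN$, the segment from $\psi$ to $r(\psi)$ avoids $\Sigma$.

By Fatou's lemma and the compactness of $\cN$, we can also choose $\varepsilon$ so small that $\varepsilon_T\int_Ae^{-r(\psi)}\mu>C'$ for all $\psi\in\cN$. Each $u$ on the segment from $r(\psi)$ to $\chi(r(\psi),T)$ lies in $\cP_\tau$ and is bounded above by the maximum of the two endpoints. By Lemma \ref{persist}, $\int_Ae^{-u}\mu>C'$, so $u\notin\Sigma$. Both segments depend continuously on $\psi$ by Proposition \ref{approx}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
If $\cN$ is empty, we apply Proposition \ref{homotopy}(i) with $\Sigma=\cE$ and obtain a complete soliton in the class $[\omega_0]$.

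Otherwise, there is a map $\theta$ from $\cN$ to a finite polyhedron which is not null-homotopic. It extends to an open neighbourhood of $\cN$ in $\cE$, and we let $\Sigma$ be the complement of this neighbourhood. Take $\tau$, $T$ and $r$ as in Proposition \ref{homotopy}. Suppose that $\chi(r(\psi),T)\notin\Sigma$ for all $\psi\in\cP$. By (ii), $\theta$ is then homotopic to a map which extends over the convex set $\cP$, a contradiction. So for each large $T$ some profile lies in $\Sigma$, and (i) gives a complete soliton in $[\omega_0]$.

For the second statement, let $\theta:\cN\to S^k$ be a map which is not null-homotopic. Extend it to a continuous map $\Theta:\cE\to\R^{k+1}$ and put $\Sigma=\{|\Theta|\leq1/2\}$. Let $\mathcal{K}$ be the space of K\"ahler forms on $N$ with the $C^\infty_{\rm loc}$-topology. Let $\mathcal{M}\subset\mathcal{K}\times\cE$ be the set of limits of pairs $(\omega_j,\chi_j)$ as in Proposition \ref{homotopy}(i). It is compact by a diagonal argument. By the last statement of Proposition \ref{compactness}, it projects homeomorphically onto a set of complete solitons in $[\omega_0]$.

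Suppose that $\dim\mathcal{M}\leq k$. Then each map $\mathcal{M}\to\R^{k+1}$ is a uniform limit of maps without zeros (\cite[Chapter VI]{HW}). By Tietze's theorem, there is thus a continuous map $\Theta':\mathcal{K}\times\cE\to\R^{k+1}$ without zeros on $\mathcal{M}$ such that $|\Theta'(\omega,\chi)-\Theta(\chi)|\leq1/4$ everywhere. Each zero of $\Theta'$ has $\chi\in\Sigma$. By the definition of $\mathcal{M}$, for large $T$ no pair $(\omega(\psi,T),\chi(\psi,T))$ is a zero. Hence
\[
\psi\mapsto\Theta'\big(\omega(r(\psi),T),\chi(r(\psi),T)\big)
\]
maps $\cP$ to $\R^{k+1}\setminus\{0\}$. On $\cN$ we have $|\Theta(\chi(r(\psi),T))|>1/2$. So the restriction to $\cN$ is homotopic in $\R^{k+1}\setminus\{0\}$ to $\Theta(\chi(r(\cdot),T))$, and by (ii) to $\theta$. This again contradicts the convexity of $\cP$. \qed

\subsection{Examples}

\begin{example}[One-dimensional cones]
If $\dim F(N)=1$, then $\cP=\{t-\av t\}$ and $\cN$ is empty. This includes the equivariant crepant K\"ahler resolutions of $(\C\times B)/\Gamma$, with $B$ a compact Calabi-Yau manifold, on which solitons are constructed in \cite{Sch2}.
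\end{example}

\begin{example}[Kleinian singularities]\label{kleinian}
Let $N$ be the minimal resolution of $\C^2/\Gamma$, where $\Gamma\subset SU(2)$ is finite and not cyclic. Then $\cP$ is the set of $\Gamma$-invariant positive measures of mass $2$ on $\mathbb{CP}^1$, and $\cN$ consists of those with an atom of mass at least $1$. So $\cN$ is the set of orbits of length two. It is empty for $E_6$, $E_7$, $E_8$ and has three points for $D_4$, and Theorem \ref{main} applies in these cases. For $D_l$ with $l\geq5$, it is a single point, although solitons exist by \cite{CD}.
\end{example}

\section{Anticanonical divisors}

In this section, we prove Theorems \ref{divisor} and \ref{stable}. Until the end of Section 6.2, we assume the hypotheses of Theorem \ref{divisor}. For $0\neq w\in W$, let $D_w\subset N^\circ$ be its divisor and put $\ell_w=\log|w|^2-\av{\log|w|^2}$. Since $N^\circ/\C^*$ is compact, $D_w$ is reduced, smooth and connected for all $w$ near $w_0$.

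By the maximum principle, $\C^*$-invariant psh functions on $N^\circ$ are constant. If some $D_w$ were empty, $\ell_{w_0}-\ell_w$ would be such a function, which is absurd. Thus $w\mapsto\ell_w$ embeds $\mathbb{P}(W)\cong\mathbb{CP}^d$ into $\cN$. The main step is to show that $\cN$ contains nothing else near $\ell_{w_0}$.

\begin{prop}\label{local}
Every $\chi\in\cN$ sufficiently close to $\ell_{w_0}$ equals $\ell_w$ for some $w\in W$.
\end{prop}

\subsection{Two integrability lemmas}
The manifold $N^\circ$ carries the complete K\"ahler metric $\omega_0+\ddb k(t)$, where $k$ is convex and increasing with $k(t)=-\log(-t)$ for $t\ll0$ and $k''=1$ for $t\gg0$. Since $K_N$ is flat, Demailly's estimate \cite[Th\'eor\`eme 5.1]{Dem} takes the following form.

\begin{itemize}
\item[(P3)] Let $\Phi$ be psh on $N^\circ$ with $\ddb\Phi\geq\theta$ for a smooth form $\theta\geq0$. Let $\alpha$ be a smooth $\bar\partial$-closed $(0,1)$-form with $i\bar\alpha\wedge\alpha\leq g\theta$, where $g\geq0$ and $\int ge^{-\Phi}\mu<\infty$. Then $\alpha=\bar\partial u$ with $\int|u|^2e^{-\Phi}\mu\leq\int ge^{-\Phi}\mu$.
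\end{itemize}

The first lemma is a global statement in the spirit of Hiep's semicontinuity theorem \cite{Hie}.

\begin{lemma}\label{nearby}
Let $1<\gamma<2$ and fix a neighbourhood of $w_0$ in $W$. If $\chi\in\cP$ is sufficiently close to $\ell_{w_0}$, then $|w|^2e^{-\gamma\chi}$ is locally integrable on $N^\circ$ for some $w$ in this neighbourhood.
\end{lemma}

\begin{proof}
Write $\gamma=2-2\delta$ and $\rho=|w_0|^2e^{-t}$. For small $\varepsilon>0$, let $\beta$ be a fixed smooth function of $\log(\rho/\varepsilon)$ with $\beta=0$ for $\rho\leq\varepsilon$ and $\beta=1$ for $\rho\geq2\varepsilon$. Set
\[
\Phi=\gamma\chi+\delta\log(|w_0|^2+\varepsilon e^t)+e^t,\qquad\theta=\delta\,\ddb\log(|w_0|^2+\varepsilon e^t).
\]
Since $\theta\geq\delta\varepsilon\rho(\rho+\varepsilon)^{-2}\,i\partial\log\rho\wedge\bar\partial\log\rho$, we have $i\partial\beta\wedge\bar\partial\beta\leq C\theta$. Here and below, $C$ is independent of $\varepsilon$ and $\chi$. By (P3), there is a solution of $\bar\partial u=w_0\bar\partial\beta$ with
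\[
\int|u|^2e^{-\Phi}\mu\leq C\int_{\{\varepsilon\leq\rho\leq2\varepsilon\}}|w_0|^2e^{-\Phi}\mu\leq C\varepsilon^{1-\delta}\int_{A\cap\{\varepsilon\leq\rho\leq2\varepsilon\}}e^{-\gamma\chi}\mu .
\]
In the last step we used homogeneity and $\int_\R e^{\delta t-e^t}dt<\infty$. The last domain has volume $O(\varepsilon)$, so for $\chi=\ell_{w_0}$ the right hand side is at most $C\varepsilon^\delta$. By (P2), the same holds for all $\chi$ in a neighbourhood of $\ell_{w_0}$ depending on $\varepsilon$. Moreover, $e^{-\gamma\chi}$ is then locally integrable near the support of $\beta$.

We replace $u$ by its Fourier component of weight $a$ with respect to $S^1$. Then $w=\beta w_0-u$ is holomorphic of weight $a$ on $N^\circ$, and it extends to an element of $W$ by Riemann's theorem. By construction, $|w|^2e^{-\gamma\chi}$ is locally integrable. As $\Phi\leq C$ on $A$, we have $\|w-w_0\|^2_{L^2(A)}\leq C\varepsilon^\delta$. It remains to choose $\varepsilon$ small.
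\end{proof}

The second lemma is a uniform version of inversion of adjunction, compare \cite{DK}.

\begin{lemma}\label{adjunction}
There is $\varepsilon_0>0$ such that the following holds for all $w$ near $w_0$. If $\chi\in\cP$ has generic Lelong number zero along $D_w$, then $|w|^{-2b}e^{-\varepsilon_0\chi}$ is locally integrable on $N^\circ$ for every $b<1$.
\end{lemma}

\begin{proof}
Away from $D_w$, this follows from (P1). To treat the points of $D_w$, we construct an auxiliary holomorphic function.

Write $w=w'\circ\pi$. The cone $N_0$ is normal, and $\dim N_0\geq2$ because $\dim W\geq2$. So $N_0$ is smooth at the general point $y$ of $\{w'=0\}$, and $dw'\neq0$ there since $dw\neq0$ on $D_w$. By Sard's theorem, we can choose $y$ to be a regular value of $\pi:D_w\to\{w'=0\}$, and hence of $\pi$. Near $\pi^{-1}(y)$, the function $\chi$ is then the pullback of a psh function under a submersion. By Siu's theorem, we can move $y$ so that its Lelong number at $y$ vanishes. By Skoda's theorem, $e^{-l\chi}$ is integrable near $\pi^{-1}(y)$ for each $l$.

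Fix $x\in\pi^{-1}(y)$ and a large $l$. The fibre $\pi^{-1}(y)$ is a connected component of $F^{-1}(F(x))$. So there is a cut-off function $\beta$, locally a function of $F$, which equals $1$ near this fibre and on whose compact support $e^{-l\chi}$ is integrable. We solve $\bar\partial u=\bar\partial\beta$ by (P3) with
\[
\Phi=l\chi+n\log|F-F(x)|^2+\log(1+|F|^2),\qquad\theta=\ddb\log(1+|F|^2).
\]
Then $u(x)=0$, so $s=\beta-u$ is holomorphic with $s(x)=1$ and
\[
\int_{N^\circ}|s|^2e^{-l\chi}(1+|F|^2)^{-n-1}\mu<\infty .
\]
We replace $s$ by a Fourier component which does not vanish at $x$. Then $X\log|s|^2$ is a constant $\kappa$. Convergence of the integral as $t\to\pm\infty$ gives $0<\kappa-l+1<(n+1)m/a$, so $0<\kappa\leq2l$ for large $l$.

The function $s$ does not vanish identically on the connected manifold $D_w$. Its zero divisor descends to the compact K\"ahler orbifold $D_w/\C^*\subset Y$, where it is cohomologous to $\frac\kappa{2\pi}\ddb t$. Its mass is therefore $O(l)$. By Lelong's inequality, $s|_{D_w}$ vanishes to order at most $C_4l$ at each point. The constant $C_4\geq1$ is independent of $\chi$ and $l$. It is also independent of $w$, since $D_w$ is $C^\infty$-close to $D_{w_0}$.

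Near a point of $D_w$, take $w$ as a coordinate and apply the Weierstrass preparation theorem to $s$ in a general direction along $D_w$. By Fubini's theorem, $|w|^{-2b'}|s|^{-2b''}$ is locally integrable whenever $b'<1$ and $b''<1/(C_4l)$. Finally, we write
\[
|w|^{-2b}e^{-\varepsilon_0\chi}=\big(|s|^2e^{-l\chi}\big)^{\varepsilon_0/l}\Big(|w|^{-\frac{2bl}{l-\varepsilon_0}}|s|^{-\frac{2\varepsilon_0}{l-\varepsilon_0}}\Big)^{1-\varepsilon_0/l}.
\]
If $\varepsilon_0\leq1/(2C_4)$ and $l$ is large in terms of $b$, the claim follows from H\"older's inequality.
\end{proof}

\subsection{Proof of Theorem \ref{divisor}}

\begin{proof}[Proof of Proposition \ref{local}]
Fix $\gamma\in(1,2)$ with $2-\gamma<\varepsilon_0$. For $\chi\in\cN$ close to $\ell_{w_0}$, take $w$ from Lemma \ref{nearby}, so close to $w_0$ that Lemma \ref{adjunction} applies. Let $\nu\geq0$ be the largest number such that $\chi-\nu\ell_w$ is psh. If $\nu\geq1$, then $\chi-\ell_w$ is psh and $\C^*$-invariant, so $\chi=\ell_w$.

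Suppose that $\nu<1$. By Siu's decomposition, $\chi=\nu\ell_w+(1-\nu)\chi'$, where $\chi'\in\cP$ has generic Lelong number zero along $D_w$. By the two lemmas, the functions
\[
g_1=|w|^{-2(\gamma\nu-1)}e^{-\gamma(1-\nu)\chi'}\quad\text{and}\quad g_2=|w|^{-2b}e^{-\varepsilon_0\chi'}
\]
are locally integrable for all $b<1$. Locally, $e^{-\chi}\leq Cg_1^\vartheta g_2^{1-\vartheta}$ provided that
\[
\vartheta(\gamma\nu-1)+(1-\vartheta)b\geq\nu,\qquad\vartheta\gamma(1-\nu)+(1-\vartheta)\varepsilon_0\geq1-\nu .
\]
For $b=1$ and $\vartheta=(1-\nu)/(2-\gamma\nu)\in(0,1/2]$, the first condition is an equality. The second one reads $(1-\vartheta)\varepsilon_0\geq\vartheta(2-\gamma)$ and holds strictly. Decreasing $\vartheta$ slightly makes both strict, so they also hold for some $b<1$. By H\"older's inequality, $e^{-\chi}$ is locally integrable, which contradicts $\chi\in\cN$.
\end{proof}

By Proposition \ref{local}, a small open ball around $[w_0]$ in $\mathbb{P}(W)$ is an open subset of $\cN$. Collapsing its complement to a point defines a continuous map $\cN\to S^{2d}$. The restriction to $\mathbb{P}(W)$ has degree $\pm1$, so this map is not null-homotopic. This proves Theorem \ref{divisor}. \qed

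\subsection{Proof of Theorem \ref{stable}}
Clearly (iii) implies (ii). A steady gradient soliton satisfies $\Ric(\omega)=\ddb f$ for some $f$, so $e^f\omega^n$ defines a flat metric on the canonical bundle. Restricting it to $M\times\{0\}$ shows that (ii) implies (i).

Assume (i), and let $a$, $F$ and $m$ belong to $M$. After raising the components of $F$ to a common power, we may assume that $k_0:=m-a\geq3$. Let $\C^*$ act diagonally on $N=M\times\C^{k_0}$. The map $(F,z_1^m,\dots,z_{k_0}^m)$ shows that $N$ is conical, and its flat volume form has weight $a+k_0=m$. So $W$ contains all components of this map, and $\dim W\geq3$.

By Sard's theorem, a general linear combination $s$ of the components of $F$ satisfies $ds\neq0$ along $\{s=0\}\cap M^\circ$. We put
\[
w_0=s+z_1^m+\dots+z_{k_0}^m\in W .
\]
At a common zero of $w_0$ and $dw_0$ we have $z=0$, $s=0$ and $ds=0$, so this point is not in $N^\circ$. Thus $D_{w_0}$ is reduced and smooth. Its dense open subset $\{z\neq0\}$ maps submersively onto $M$. The fibres $\{z\neq0\,|\,\sum z_j^m=-s(x)\}$ are connected because $k_0\geq3$. Hence $D_{w_0}$ is connected.

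Theorems \ref{divisor} and \ref{main} now give (iii) for $k=k_0$. For $k>k_0$, we take the product with $k-k_0$ suitably scaled cigar solitons \cite{Ham}. \qed

\subsection{Examples}

\begin{example}[Canonical bundles]
Let $B$ be a compact K\"ahler manifold such that $K_B^{-m}$ is globally generated for some $m\geq4$. Then the total space of $K_B$ is a conical Calabi-Yau manifold with $a=1$. By the previous proof, $K_B\oplus\mathcal{O}_B^{\oplus(m-1)}$ carries complete steady solitons in every K\"ahler class. Their vector field vanishes exactly on the zero section $B$. If $B$ is Fano, then $m$ can be chosen to depend only on $\dim B$ by \cite{Kol}.
\end{example}

\begin{example}[Vector bundles]
Let $E\to B$ be a bundle of rank $r\geq3$ over a compact K\"ahler manifold with $\det E\cong K_B$ and $E^*$ globally generated. Its total space is conical and Calabi-Yau with $a=r$. The space $W=H^0(B,\operatorname{Sym}^rE^*)$ has no base points off the zero section, so a general $D_w$ is reduced and smooth. It is connected, since hypersurfaces in $\mathbb{CP}^{r-1}$ are connected. Hence Theorem \ref{divisor} applies. This includes the cotangent bundles of all flag varieties of dimension at least three. The case of $T^*\mathbb{CP}^r$ is contained in \cite{DW} and \cite{Sch1}.
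\end{example}

\begin{example}[Euclidean space]
For $N=\C^n$ with $n\geq3$ and the scalar action, $W$ is the space of forms of degree $n$. We obtain a family of solitons of dimension at least $2\binom{2n-1}{n}-1$, all with the vector field of Cao's soliton \cite{Cao}. This exceeds the real dimension $2n^2$ of the group $GL(n,\C)$ of biholomorphisms preserving the vector field, and it grows exponentially in $n$.
\end{example}

\end{document}
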